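\documentclass[10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,body={160mm,235mm},centering]{geometry}
\usepackage{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bB}{\mathbb B}
\newcommand{\bM}{\mathbb M}
\newcommand{\bC}{\mathbf C}
\newcommand{\mW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\sF}{\mathscr F}
\newcommand{\sH}{\mathscr H}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{THM}{Theorem}
\newtheorem{lem}[THM]{Lemma}
\newtheorem{PROP}[THM]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\theoremstyle{remark}
\newtheorem{REM}{Remark}

\begin{document}
\title[Classification of stable SDEs with Besov drift]{On the classification of stable-driven Stochastic Differential Equations with Besov drift, down to the critical regularity}
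\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Markov processes which are the sum of a non degenerate symmetric $\alpha$-stable noise, $\alpha\in(1,2]$, and of a term of zero energy, and whose mean displacement in time $h$ is $O(h^{1+\beta/\alpha})$. An explicit linear functional of the mean displacement, the renormalized drift, is a bi-Lipschitz chart from these processes onto a neighbourhood of $0$ in the parabolic Besov space of regularity $\beta$. This holds for all $\beta\in(1-\alpha,0)$, where smallness can be scaled away. If $\alpha<2$, it also holds at the critical value $\beta=1-\alpha$. No enhancement, randomness or condition on the divergence is required. We deduce a renormalization theorem valid for every drift and a necessary and sufficient condition for convergence in law. Above the Young threshold $(1-\alpha)/2$ we obtain the converse of the well-posedness theorem of Chaudru de Raynal and Menozzi. Below it, we prove that every subcritical drift has Markov solutions and we describe all of them.
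\end{abstract}
\maketitle

\section{Introduction}
\subsection{Statement of the problem and related literature}
We study the \emph{formal} equation in $\R^d$
\begin{equation}\label{SDE}
X_t=x+\int_0^tF(s,X_s)ds+\mW_t,
\end{equation}
where $\mW$ is a symmetric $\alpha$-stable process, $\alpha\in(1,2]$, and $F$ is a distribution of H\"older--Besov regularity $\beta<0$. Under the dilations which preserve the noise, such a drift fades at small scales if $\beta>1-\alpha$ and keeps its size if $\beta=1-\alpha$. One therefore hopes for a theory on this whole range, telling which distributions can serve as drifts and which processes are obtained. The known results fall into three groups.

\smallskip
\emph{The Young regime: $\beta>(1-\alpha)/2$.} Here the product $F\cdot Du$ in the Kolmogorov equation is defined and \eqref{SDE} is well posed in law. For $\alpha=2$ we refer to \cite{BC,FIR,ZZ,IR}. For $\alpha<2$ this is due to Athreya, Butkovsky and Mytnik \cite{ABM} when $d=1$, and to Ling and Zhao \cite{LZ} and Chaudru de Raynal and Menozzi \cite{CM} in any dimension. The latter work is our starting point. It covers time dependent Lebesgue--Besov drifts and singular spectral measures. Following Delarue and Diel \cite{DD}, it also identifies the dynamics: the conditional mean of an increment of $X$ over a time $h$ is the average of $F$ along the noise, up to an error $o(h)$. Pathwise uniqueness may fail for every $\beta<0$, already for $\alpha=2$ \cite{HR}, so all our results concern laws.

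\smallskip
\emph{Below the Young threshold.} Delarue and Diel \cite{DD} and Cannizzaro and Chouk \cite{CC} for $\alpha=2$, and Kremp and Perkowski \cite{KP1} for $\alpha\le2$, reach $\beta>(2-2\alpha)/3$. They need $F$ to come with an enhancement, which is usually built by Gaussian computations. Without such additional data, weak solutions need not be unique \cite{KP2}.

\smallskip
\emph{Near the critical scaling.} The results known to us use some structure of the drift, such as a vanishing divergence \cite{GP,HZ,CHZ} or a form-boundedness condition \cite{KV,KY}.

\smallskip
To our knowledge, the set of all processes that \eqref{SDE} can produce has not been described, even in the Young regime, and there is no theory for general drifts in the critical H\"older--Besov space.

\subsection{Aim of the paper}
We reverse the usual order and start from the processes. We consider all Markov processes of the form ``noise plus zero energy'' whose mean displacement has the size predicted by a drift of regularity $\beta$. We show that they are parametrized by one distribution of regularity $\beta$, which is subject to no constraint other than its size (Theorem \ref{T1}). This gives a well-posed renormalized version of \eqref{SDE} for every drift, including small critical ones when $\alpha<2$ (Theorem \ref{T2}). We then return to \eqref{SDE} itself and describe its Markov solutions on both sides of the Young threshold (Theorems \ref{T3} and \ref{T4}).

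The mechanism is that \emph{the mean displacement determines the law}. Suppose that two kernels have the same mean, and compose $K$ steps of each. In the natural units, their distance on smooth test functions is multiplied by about $K^{1-2/\alpha}$, which does not grow. Hence only a difference of means can be amplified from small to large scales. We never multiply distributions, and we do not use a Zvonkin diffeomorphism.

Several ideas are borrowed. The comparison of kernels is Lindeberg's replacement method, iterated over scales in the spirit of Bricmont and Kupiainen \cite{BK}. The moment bound is L\^e's stochastic sewing argument \cite{Le}, and the H\"older estimate uses the doubling of variables of Ishii and Lions \cite{IL}. We integrate one part of a flow equation from large scales and the other part from small scales, as is done in Polchinski's method and in Duch's work on singular SPDEs \cite{Duch}. This plays the role of the low regularity sewing lemma of \cite{BZ}. Finally, Theorem \ref{T4} is an analogue for laws of the Lyons--Victoir theorem \cite{LV} and of the parametrizations of rough paths and models in \cite{TZ,BH}. There, the number of parameters diverges as criticality is approached. Here one vector field suffices up to the critical exponent.

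\subsection{Overview of the paper}\hfill

\medskip
\noindent\textbf{Framework.} If $\alpha=2$, $\mW$ is a Brownian motion. If $\alpha<2$, it is a symmetric stable process whose spectral measure is not carried by a hyperplane; this measure may be singular. Let $L^\alpha$ be the generator, let $p_h$ be the density of $\mW_h$, and write $p_hf=\E f(\cdot+\mW_h)$. From \cite[Section 3.1]{CM},
\begin{equation}\label{HK}
\int|y|^a|D^kp_h(y)|dy\le C_ah^{(a-k)/\alpha},\qquad k\in\{0,1,2\},\quad 0\le a<\alpha,\quad h>0.
\end{equation}
Time runs over $\R$. We denote by $\|\cdot\|$ the supremum norm and by $\bC$ the space of bounded uniformly continuous functions on $\R^{1+d}$, scalar or vector valued. Set
$$S_hg(t,x)=p_h[g(t+h,\cdot)](x),\qquad R_\lambda=\int_0^\infty e^{-\lambda h}S_hdh,\qquad \cL=\partial_t+L^\alpha .$$
Then $(S_h)$ is a strongly continuous contraction semigroup on $\bC$ with generator $\cL$. For bounded Borel $g$,
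\begin{equation}\label{RES}
R_\lambda g\in\bC,\qquad \|DR_\lambda g\|\le C\lambda^{1/\alpha-1}\|g\|,\qquad \|(I-S_h)R_\lambda g\|\le2(h\wedge\lambda^{-1})\|g\|.
\end{equation}
The operator $1-\cL$ is weak-$*$ continuous from $L^\infty$ to distributions. It is injective, as one sees by mollifying and applying $R_1$. For a distribution $F=(1-\cL)v$ with $v\in\bC$, we may thus define
$$\sF_h[F]=v-S_hv+\int_0^hS_rv\,dr,\qquad R_\lambda F=v-(\lambda-1)R_\lambda v=\int_0^\infty\lambda e^{-\lambda h}\sF_h[F]dh .$$
When $F$ is a function, $\sF_h[F]=\int_0^hS_rFdr$ is the average of $F$ along the noise, as in \cite{CM}. In general, $\sF_{h+k}=\sF_h+S_h\sF_k$. For $\chi\in(0,1)$, let $\bB_\chi$ be the Banach space of those $\R^d$-valued $F$ for which
$$\|F\|_\chi:=\sup_{0<h\le1}h^{-\chi}\|\sF_h[F]\|<\infty .$$
We take this thermic condition as the definition of the parabolic H\"older--Besov space of regularity $\beta=\alpha(\chi-1)$. For $\gamma<1$ and $h\le1$, one has $\|p_hG\|\le Ch^{-(1-\gamma+d/p)/\alpha}\|G\|_{\bB^{\gamma-1}_{p,q}}$, see \cite[Section 3.2]{CM}. By H\"older's inequality in time, and after extension by zero,
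\begin{equation}\label{EMB}
L^r([0,T],\bB^{\gamma-1}_{p,q})\subset\bB_\chi\qquad\text{if }\ \alpha\chi=\alpha+\gamma-1-\frac dp-\frac\alpha r>0 .
\end{equation}
Our standing assumption is
\begin{equation}\label{A}\tag{A}
1/\alpha\le\chi<1\qquad\text{and}\qquad\chi>1/2 .
\end{equation}
In other words $1-\alpha\le\beta<0$, and only the Brownian endpoint $(\alpha,\beta)=(2,-1)$ is excluded. We put
$$\chi_2:=2\chi-1/\alpha .$$
The Young regime is $\chi_2>1$. In the setting of \eqref{EMB}, this is exactly the condition (GR-D) under which \cite{CM} builds the dynamics and proves weak well-posedness.

\medskip
\noindent\textbf{The processes.} No drift appears in the next two definitions.

\begin{df}\label{D1}
A \emph{perturbation of the noise} started at $z=(t,x)$ is a process $Y_r=x+A_r+\mW_r$, $r\ge0$, on a space with a filtration $(\mathcal F_r)$. Here $\mW$ is an $(\mathcal F_r)$-L\'evy process with generator $L^\alpha$, and $A$ is continuous, adapted, square integrable, null at $0$ and of zero energy: $\sum_i\E|A_{r_{i+1}}-A_{r_i}|^2\to0$ as the mesh of a partition of a compact interval tends to $0$. We write $Z_r=(t+r,Y_r)$ and $\E_r=\E[\,\cdot\,|\mathcal F_r]$.
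\end{df}

\begin{df}\label{D2}
$\bM_\chi$ is the set of Markov transition functions $P=(P_{s,t})_{s\le t}$ on $\R^d$ such that:
\begin{itemize}
\item[(i)] from every $z$ starts a perturbation of the noise which is $(\mathcal F_r)$-Markov with transition function $P$;
\item[(ii)] the \emph{mean displacement} $m_h(t,x)=\int(y-x)P_{t,t+h}(x,dy)$ satisfies
$$\|P\|_\chi:=\sup_{0<h\le1}h^{-\chi}\|m_h\|<\infty;$$
\item[(iii)] for every $t$, the map $(s,x)\mapsto P_{s,t}(x,\cdot)$ is weakly continuous.
\end{itemize}
We write $P^n\to P$ if, from every starting point, the processes converge in law in the Skorokhod space.
\end{df}
When $\chi>1/\alpha$, condition (iii) follows from the other two (Proposition \ref{AUTO}). For $b\in\bC$, we denote by $P^b\in\bM_\chi$ the transition function of the classical equation with drift $b$.

\medskip
\noindent\textbf{The renormalized drift and the associated well-posedness results.} For $P\in\bM_\chi$, set
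$$T_hg(t,x)=P_{t,t+h}[g(t+h,\cdot)](x),\qquad U_\lambda=\int_0^\infty e^{-\lambda h}T_hdh,\qquad u_\lambda=\int_0^\infty\lambda e^{-\lambda h}m_hdh .$$
The Markov property gives $m_{h+k}=m_h+T_hm_k$, hence $\|u_\lambda\|\le C\|P\|_\chi\lambda^{-\chi}$ for $\lambda\ge1$. The \emph{renormalized drift} of $P$ is
\begin{equation}\label{DEFR}
\cR(P):=(1-\cL)\int_1^\infty R_\lambda u_\lambda\,d\lambda .
\end{equation}
It belongs to $\bB_\chi$, because the last bound in \eqref{RES} shows that, for any $\vartheta\in(0,1)$,
\begin{equation}\label{LIN}
\sup_{\lambda\ge1}\lambda^\vartheta\|w_\lambda\|<\infty\quad\Longrightarrow\quad(1-\cL)\int_1^\infty R_\lambda w_\lambda\,d\lambda\in\bB_\vartheta .
\end{equation}
If $m_h$ is replaced by $\sF_h[F]$, formula \eqref{DEFR} returns $F$, since $\int_1^\infty R_\lambda R_\lambda F\,d\lambda=R_1F$. Roughly speaking, the component of $\cR(P)$ at scale $h^{1/\alpha}$ is read from the average velocity over a time $h$, and no limit $h\to0$ is taken.

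Let $\mathsf W_1$ be the Wasserstein distance of order one. Given $\eps_0$, put $\bM_\chi^0=\{P\in\bM_\chi:\|P\|_\chi\le\eps_0\}$.

\begin{THM}[Classification]\label{T1}
Under \eqref{A}, there exist $\eps_0\in(0,1]$ and $C$ with the following properties.
\begin{itemize}
\item[(i)] For all $P,P'\in\bM^0_\chi$,
$$\tfrac23\|\cR(P)-\cR(P')\|_\chi\le\sup_{t,x,\,0<h\le1}h^{-\chi}\,\mathsf W_1\big(P_{t,t+h}(x,\cdot),P'_{t,t+h}(x,\cdot)\big)\le C\|\cR(P)-\cR(P')\|_\chi .$$
\item[(ii)] Every $F\in\bB_\chi$ with $\|F\|_\chi\le\eps_0/4$ is the renormalized drift of exactly one element $Q^F$ of $\bM_\chi^0$. Every $P$ with $\|P\|_\chi\le\eps_0/6$ is of this form.
\item[(iii)] Let $P\in\bM^0_\chi$. Any perturbation of the noise such that $\E_r[Y_{r+h}-Y_r]=m_h(Z_r)$ for all $r\ge0$ and $h\le1$ is Markov with transition function $P$.
\end{itemize}
\end{THM}

\begin{THM}[Convergence and renormalization]\label{T2}
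Assume \eqref{A}.
\begin{itemize}
\item[(i)] $\bM^0_\chi$ is sequentially compact. In this set, $P^n\to P$ if and only if $\cR(P^n)\to\cR(P)$ as distributions.
\item[(ii)] If $G\in\bC$ and $\|G\|_\chi\le\eps_0/4$, there is a counterterm $c[G]\in\bC$ such that $Q^G=P^{G-c[G]}$. It belongs to $C_b^\infty$ if $G$ does.
\item[(iii)] Let $\|F\|_\chi\le\eps_0/4$. Let $F_n\in\bC$ tend to $F$ as distributions, with $\|F_n\|_\chi\le\eps_0/4$; any space-time mollification by probability densities will do. Then the solutions of
$$dX^n_t=\big(F_n-c[F_n]\big)(t,X_t^n)dt+d\mW_t$$
converge in law to $Q^F$, from every starting point.
\end{itemize}
\end{THM}

\begin{REM}[On the smallness assumption]\label{SCAL}
Replace $Y$ by $\tau^{-1/\alpha}Y_{\tau\cdot}$ and $F$ by $\tau^{1-1/\alpha}F(\tau\cdot,\tau^{1/\alpha}\cdot)$. This preserves $\bM_\chi$ and $\bB_\chi$, and $m_h$ and $\sF_h$ transform in the same way. For $\tau\le1$ the norms are multiplied by at most $\tau^{\chi-1/\alpha}$. So if $\chi>1/\alpha$, smallness is only a choice of the unit of time in \eqref{DEFR}, and the theorems cover \emph{all} of $\bB_\chi$ and $\bM_\chi$. If $\chi=1/\alpha$, the same is true for the drifts with $\|\sF_h\|=o(h^{1/\alpha})$, such as those in \eqref{EMB} with $r<\infty$. We make no claim about general large critical drifts.
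\end{REM}

\begin{REM}[On the counterterm]\label{CT}
The counterterm is given by \eqref{DEFC} below. It depends on $(t,x)$ and is a non local functional of the drift. It is of second order: if $\chi_2<1$ and $F_n=nR_nF$, we will see that
$$\|F_n\|\le C\|F\|_\chi\,n^{1-\chi},\qquad\|c[F_n]\|\le C\|F\|_\chi^2\,n^{1-\chi_2}.$$
Some correction is unavoidable, see Remark \ref{NEED}. The map $F\mapsto Q^F$ commutes with translations, so that time independent drifts give time homogeneous processes.
\end{REM}

\medskip
\noindent\textbf{Back to the dynamics.} We now relate $\bM_\chi$ to \eqref{SDE} without any renormalization. As in Davie's approach to rough equations \cite{Davie}, a local expansion serves as the definition. In the Young regime it is the expansion of the conditional mean established in \cite[Section 4.1]{CM}.

\begin{df}\label{D3}
Let $\chi>1/\alpha$. We say that $P\in\bM_\chi$ \emph{has drift} $F\in\bB_\chi$, or is a Markov solution of \eqref{SDE}, if
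\begin{equation}\label{DAV}
\sup_{0<h\le1}h^{-\chi_2}\|m_h-\sF_h[F]\|<\infty .
\end{equation}
\end{df}
There is no smallness assumption in the next two results.

\begin{THM}[Young regime]\label{T3}
Let $(1-\alpha)/2<\beta<0$. The relation ``$P$ has drift $F$'' is a bijection between $\bM_\chi$ and $\bB_\chi$. When it holds, the processes of Definition \ref{D2} satisfy
$$Y_r=x+\lim\sum_i\sF_{r_{i+1}-r_i}[F](Z_{r_i})+\mW_r,$$
the limit being taken in $L^2$ along partitions of $[0,r]$ with vanishing mesh.
\end{THM}
This is the weak formulation of \cite{CM}. The main novelty is the converse direction: every Markov process with this regularity solves \eqref{SDE}, for one and only one Besov drift.

\begin{THM}[Below the Young threshold]\label{T4}
Let $1-\alpha<\beta<(1-\alpha)/2$. Every $F\in\bB_\chi$ is a drift of infinitely many elements of $\bM_\chi$. For $P\in\bM_\chi$, the following are equivalent:
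\begin{itemize}
\item[(a)] $P$ has drift $F$;
\item[(b)] $\cR(P)-F\in\bB_{\chi_2}$;
\item[(c)] there are $b_n\in C_b^\infty$, bounded in $\bB_\chi$, such that $b_n\to F$ as distributions, $P^{b_n}\to P$, and the supremum in \eqref{DAV} for the pair $(P^{b_n},b_n)$ is bounded in $n$.
\end{itemize}
\end{THM}
Thus, in the chart of Theorem \ref{T1}, the solutions form an affine space directed by the Besov space of regularity $2\beta+\alpha-1$. The value $\beta=(1-\alpha)/2$ is covered by Theorems \ref{T1} and \ref{T2} only.

\medskip
\noindent\textbf{Organization of the paper.} Section \ref{S2} states four estimates and derives Theorems \ref{T1} and \ref{T2} from them. The estimates are proved in Section \ref{S3}, and Theorems \ref{T3} and \ref{T4} in Section \ref{S4}. Section \ref{S5} deals with the continuity assumption and with the optimality of \eqref{A}. An oscillatory construction is deferred to the appendix.

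\medskip
\noindent\textbf{Notations.} Unless otherwise indicated, $C$ depends only on $d$, $\chi$ and the law of $\mW$. It never depends on $\eps_0$, which will be decreased finitely many times. We write $[f]=\sup_{y\ne y'}|f(y)-f(y')|/|y-y'|^{1/2}$, and $[g]=\sup_t[g(t,\cdot)]$ for space-time functions. Objects attached to $P'$ carry a prime.

\section{Well-posedness of the renormalized equation: proofs of Theorems \ref{T1} and \ref{T2}}\label{S2}
\subsection{The underlying estimates}
Fix $\bar\chi\in(\chi,1)$ with $2\bar\chi-1/\alpha>1$. A \emph{gauge} is a function $\omega:(0,1]\to\R_+$ such that $h^{-\chi}\omega(h)$ is non decreasing and $h^{-\bar\chi}\omega(h)$ is non increasing. Sums and minima of gauges are gauges. We say that $\omega$ \emph{dominates} a family $(g_h)$ if $\|g_h\|\le\omega(h)$ for $h\le1$.

\begin{lem}\label{MOM}
Let $Y$ be a perturbation of the noise such that
\begin{equation}\label{HYP}
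|\E_r[Y_{r+h}-Y_r]|\le\eps h^\chi\quad\text{a.s.},\qquad r\ge0,\ h\le1 .
\end{equation}
Then $\E_r[|A_{r+h}-A_r|^q]^{1/q}\le C_q\eps h^\chi$ for all $q\ge1$, $r\ge0$ and $h\le1$.
\end{lem}

\begin{lem}\label{HOL}
If $P\in\bM^0_\chi$ and $0\le t-s\le1$, then $[P_{s,t}f]\le2[f]$.
\end{lem}

\begin{PROP}[The mean controls the law]\label{LAW}
Let $P\in\bM_\chi^0$ and let $\omega$ be a gauge. Let $Y$ be a perturbation of the noise which satisfies \eqref{HYP} with $\eps=1$, and
$$|\E_r[Y_{r+h}-Y_r]-m_h(Z_r)|\le\omega(h)\quad\text{a.s.},\qquad r\ge0,\ h\le1 .$$
Then, for $f:\R^d\to\R$, $r\ge0$ and $h\le1$,
$$|\E_rf(Y_{r+h})-T_hf(Z_r)|\le C\omega(h)\min\big({\rm Lip}(f),\,h^{-1/(2\alpha)}[f]\big).$$
\end{PROP}

The non linear part of the problem is carried by
\begin{equation}\label{DEFC}
e_\lambda:=(U_\lambda-R_\lambda)u_\lambda,\qquad\cC(P):=\int_1^\infty(\lambda-1)e_\lambda\,d\lambda\quad\text{(when the integral converges).}
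\end{equation}

\begin{PROP}[The renormalized drift controls the mean]\label{FLOW}
Let $P,P'\in\bM^0_\chi$ and let $\omega,\bar\omega$ be gauges.
\begin{itemize}
\item[(i)] If $\omega$ dominates $m-m'$, then $\frac32\omega$ dominates $\sF[\cR(P)-\cR(P')]$. If $\omega$ dominates the latter family, then $2\omega$ dominates the former.
\item[(ii)] If $\omega$ dominates $m-m'$ and $\bar\omega$ dominates $m$ and $m'$, then
$$\lambda\|e_\lambda-e'_\lambda\|\le C\lambda^{1/\alpha}\omega(1/\lambda)\bar\omega(1/\lambda),\qquad\lambda\ge1 .$$
\item[(iii)] If $\chi_2<1$, then $\|m_h-\sF_h[\cR(P)]\|\le C\|P\|_\chi^2h^{\chi_2}$ for $h\le1$.
\item[(iv)] Suppose that $\|m_h\|=O(h^\vartheta)$, with $\vartheta\in[\chi,\bar\chi]$ and $2\vartheta-1/\alpha>1$. Then $\cC(P)$ converges in supremum norm, and $\|m_h-\sF_h[\cR(P)-\cC(P)]\|=O(h^{2\vartheta-1/\alpha})$.
\end{itemize}
\end{PROP}
The noise itself is an admissible $P'$, for which $T'=S$ and $m'$, $u'$, $e'$, $\cR(P')$ all vanish. We will also use that
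\begin{equation}\label{ZERO}
\|\sF_h[F]\|=o(h)\quad\Longrightarrow\quad F=0,
\end{equation}
which follows from $\|\sF_h\|\le n\|\sF_{h/n}\|$.

\subsection{From the estimates to the SDE results}\hfill

\smallskip
\noindent\emph{(i) Stability and uniqueness.} Since $|m_h-m'_h|$ is at most the $\mathsf W_1$ distance of the kernels, the lower bound in Theorem \ref{T1}(i) follows from Proposition \ref{FLOW}(i). By the same statement, $2\|\cR(P)-\cR(P')\|_\chi h^\chi$ dominates $m-m'$. Proposition \ref{LAW}, applied to a process with transition function $P'$, gives the upper bound. In particular $\cR$ is injective on $\bM^0_\chi$. Theorem \ref{T1}(iii) is Proposition \ref{LAW} with $\omega=0$. We also record that
\begin{equation}\label{NORMS}
\tfrac12\|P\|_\chi\le\|\cR(P)\|_\chi\le\tfrac32\|P\|_\chi,\qquad P\in\bM^0_\chi .
\end{equation}

\smallskip
\noindent\emph{(ii) Classical drifts.} Let $b\in\bC$; we recall the standard perturbation theory. Weak solutions exist by tightness. By \eqref{RES}, for large $\lambda$ and $g\in\bC$, the function $\phi=R_\lambda(I-b\cdot DR_\lambda)^{-1}g$ solves $(\lambda-\cL-b\cdot D)\phi=g$, with $\phi,D\phi,\cL\phi\in\bC$. It\^o's formula, applied to mollifications of $\phi$, gives $\phi(Z_r)=\E_r\int_0^\infty e^{-\lambda k}g(Z_{r+k})dk$ for every weak solution. Hence the solution is unique in law and Markov. By the Hille--Yosida theorem, $(T^b_h)$ is a strongly continuous semigroup on $\bC$, generated by $\cL+b\cdot D$ on the domain of $\cL$. So $P^b\in\bM_\chi$, $m_h=\int_0^hT^b_rb\,dr$ and $u_\lambda=U^b_\lambda b$.

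The resolvent identity extends the bound $\|DU_\lambda^b\|\le C_b\lambda^{1/\alpha-1}$ from large $\lambda$ to all $\lambda\ge1$. For small $a\in\bC$ we thus have, uniformly in $\lambda\ge1$,
$$\lambda U_\lambda^{b+a}=\lambda U^b_\lambda\sum_{k\ge0}(a\cdot DU^b_\lambda)^k .$$
Moreover,
$$e_\lambda=U^b_\lambda\big(b\cdot DR_\lambda U_\lambda^bb\big)=\lambda^{1/\alpha-3}\,(\lambda U^b_\lambda)\,(b\cdot\lambda^{1-1/\alpha}DR_\lambda)\,(\lambda U_\lambda^b)\,b .$$
As $\int_1^\infty\lambda^{1/\alpha-2}d\lambda<\infty$, the map $\Gamma(b):=b+\cC(P^b)$ is analytic from $\bC$ to $\bC$, with $\Gamma(0)=0$ and $d\Gamma(0)=I$.

Next, $\|m_h^{b+a}-m_h^b\|\le h\|a\|+h\sup_{r\le1}\|(T_r^{b+a}-T_r^b)b\|$ for $h\le1$. By the Trotter--Kato theorem, $b\mapsto\|P^b\|_\chi$ is therefore continuous, and $O:=\{b\in\bC:\|P^b\|_\chi<\eps_0\}$ is open. Finally $\|m^b_h-\sF_h[b]\|=o(h)$ by strong continuity. Proposition \ref{FLOW}(iv) with $\vartheta=\bar\chi$, together with \eqref{ZERO}, gives
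$$\cR(P^b)=\Gamma(b),\qquad b\in O .$$

\smallskip
\noindent\emph{(iii) Existence for bounded renormalized drifts.} Let $b,b'\in O$. By Proposition \ref{FLOW}(i), we may use in Proposition \ref{FLOW}(ii) the gauges $\omega=2\|\Gamma(b)-\Gamma(b')\|h^{\bar\chi}$ and $\bar\omega=2(\|\Gamma(b)\|+\|\Gamma(b')\|)h^{\bar\chi}$. The resulting bound is integrable in $\lambda$ by the choice of $\bar\chi$. Since $b=\Gamma(b)-\cC(P^b)$, we get
\begin{equation}\label{APR}
\|b-b'\|\le C\big(1+\|\Gamma(b)\|+\|\Gamma(b')\|\big)\|\Gamma(b)-\Gamma(b')\| .
\end{equation}
So $\Gamma$ is injective on $O$, and $d\Gamma(b)$ is bounded below for each $b\in O$. Among the operators which are bounded below, the invertible ones form an open and closed subset. Hence $d\Gamma$ is invertible on the connected component $O_0$ of $0$ in $O$, and $\Gamma$ is a smooth diffeomorphism from $O_0$ onto an open set.

Let $G\in\bC$ with $\|G\|_\chi\le\eps_0/4$. The set of $\tau\in[0,1]$ such that $\tau G\in\Gamma(O_0)$ is open and contains $0$. It is also closed. Indeed, if $\Gamma(b_n)=\tau_nG$ with $b_n\in O_0$ and $\tau_n\to\tau$, then $b_n$ converges to some $b$ by \eqref{APR}. By \eqref{NORMS}, $\|P^b\|_\chi\le\eps_0/2$, so $b\in O$ and hence $b\in O_0$.

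Thus $G=\Gamma(b)$ for some $b\in O_0$, that is, $Q^G=P^b$ and $c[G]=\cC(P^b)$. The map $\Gamma^{-1}$ is smooth and commutes with translations, so it preserves $C_b^\infty$. This proves Theorem \ref{T2}(ii).

\smallskip
\noindent\emph{(iv) Compactness.} Let $P^n\in\bM^0_\chi$. Equip measures with the distance $\sup_{[f]\le1}|\mu f-\nu f|$. By Lemmas \ref{MOM} and \ref{HOL} and the Chapman--Kolmogorov equation, $P^n_{s,t}(x,\cdot)$ is H\"older continuous, of order $1/2$ in $x$ and $1/(2\alpha)$ in $s$ and $t$, locally uniformly and uniformly in $n$. Its moments of any order $a\in(1,\alpha)$ are bounded in the same way. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly to a continuous family $P$. The Chapman--Kolmogorov equation passes to the limit, and $m^n_h\to m_h$ pointwise. Hence $\|m_h\|\le\eps_0h^\chi$ for $h\le1$.

Fix a starting point and let $Y^n=x+A^n+\mW^n$ be the corresponding processes. By Lemma \ref{MOM} and Kolmogorov's criterion, $(A^n,\mW^n)$ is tight in $C(\R_+,\R^d)\times D(\R_+,\R^d)$. Let $(A,\mW)$ be a limit point, with its natural filtration. It has no fixed discontinuity, so we can pass to the limit against bounded continuous functions of finitely many values of the past. This shows that the increments of $\mW$ are independent of the past, and that $Y=x+A+\mW$ is Markov with transition function $P$. Moreover $\E|A_{r+h}-A_r|^2\le Ch^{2\chi}$ with $2\chi>1$, so $A$ has zero energy.

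Therefore $P\in\bM^0_\chi$ and $P^n\to P$ along the subsequence. By dominated convergence in \eqref{DEFR}, we also have $\cR(P^n)\to\cR(P)$ along it. Since $\cR$ is injective, Theorem \ref{T2}(i) follows.

\smallskip
\noindent\emph{(v) Conclusion.} Let $F$ and $F_n$ be as in Theorem \ref{T2}(iii). Such sequences exist, because mollification commutes with $\sF_h$. Any limit point of $Q^{F_n}$ has renormalized drift $F$. Hence $Q^F$ exists and $Q^{F_n}\to Q^F$. With \eqref{NORMS}, this completes the proofs of Theorems \ref{T1} and \ref{T2}.

For Remark \ref{CT}, note that $\|R_nF\|\le C\|F\|_\chi n^{-\chi}$ and $\|nR_nF\|_\chi\le\|F\|_\chi$. So $C\|F\|_\chi\min(h^\chi,n^{\bar\chi-\chi}h^{\bar\chi})$ dominates $\sF[nR_nF]$. It remains to apply Proposition \ref{FLOW}(i) and to integrate Proposition \ref{FLOW}(ii). \qed

\section{Analysis of the transition functions}\label{S3}
\subsection{Mathematical tools}
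\begin{proof}[Proof of Lemma \ref{MOM}]
As $\mW$ is a martingale, \eqref{HYP} also holds for $A$. Let $r_i=r+i2^{-n}h$ and $\Sigma_n=\sum_{i<2^n}\E_{r_i}[A_{r_{i+1}}-A_{r_i}]$. The difference $A_{r+h}-A_r-\Sigma_n$ is a sum of orthogonal terms, and it tends to $0$ in $L^2$ because $A$ has zero energy. We have $|\Sigma_0|\le\eps h^\chi$, and $\Sigma_{n+1}-\Sigma_n$ is a sum of $2^n$ martingale differences, each bounded by $2\eps(2^{-n}h)^\chi$. By Azuma's inequality, its conditional $L^q$ norm is at most $C_q\eps h^\chi2^{-n(\chi-1/2)}$. We sum over $n$.
\end{proof}

Let $\sH$ be the space of functions $f$ on $\R^d$ with $\sup_{0<|y-y'|\le1}|f(y)-f(y')|/|y-y'|^{1/2}<\infty$. They grow at most linearly. For $x\in\R^d$ and $0<\ell\le1$, set
$$w_{x,\ell}(y)=1+\frac{|y-x|}\ell,\qquad\cN_{x,\ell}(f)=\sup_{0<|y-y'|\le\ell}\frac{|f(y)-f(y')|}{(|y-y'|/\ell)^{1/2}\,w_{x,\ell}(y)} .$$
The weight allows for second order Taylor remainders, although the noise may have no second moment. Note that $f\in\sH$ if and only if $\sup_x\cN_{x,\ell}(f)<\infty$, and that truncating the values of $f$ does not increase $\cN_{x,\ell}(f)$. We have
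\begin{align}
\cN_{x,\ell}(f)&\le\min\big(\ell\,{\rm Lip}(f),\,\ell^{1/2}[f]\big),\label{N1}\\
\cN_{y,\sigma}(f)&\le(\sigma/\ell)^{1/2}w_{x,\ell}(y)\,\cN_{x,\ell}(f),\qquad\sigma\le\ell,\label{N2}\\
|f(y+v)-f(y)|&\le2\cN_{x,\ell}(f)\big((|v|/\ell)^{1/2}+|v|/\ell\big)\big(w_{x,\ell}(y)+|v|/\ell\big).\label{N3}
\end{align}
The second line comes from $w_{x,\ell}(y')\le w_{x,\ell}(y)w_{y,\sigma}(y')$. For the third, cut the segment into $\lceil|v|/\ell\rceil$ pieces.

\begin{lem}\label{FREEZE}
Let $f\in\sH$ and $h=\sigma^\alpha\le1$.
\begin{itemize}
\item[(a)] $|D^kp_hf(y)|\le C\sigma^{-k}\cN_{y,\sigma}(f)$ for $k=1,2$.
\item[(b)] Under \eqref{HYP} with $\eps\le1$, $\ |\E_rf(Y_{r+h})-p_hf(Y_r)|\le C(\eps h^{\chi-1/\alpha})^{1/2}\cN_{Y_r,\sigma}(f)$.
\end{itemize}
\end{lem}
\begin{proof}
(a) Let $f_\sigma$ be a mollification of $f$ at scale $\sigma$. Then $|f-f_\sigma|+\sigma^k|D^kf_\sigma|\le C\cN_{y,\sigma}(f)w_{y,\sigma}$. Write $D^kp_hf=p_h(D^kf_\sigma)+(D^kp_h)\star(f-f_\sigma)$ and use \eqref{HK} with $a=0,1$.

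(b) Apply \eqref{N3} with $x=Y_r$, $\ell=\sigma$, $y=Y_r+\mW_{r+h}-\mW_r$ and $v=A_{r+h}-A_r$. The last factor is bounded in conditional $L^a$ norm for $a\in(1,\alpha)$. By Lemma \ref{MOM}, the preceding one has conditional $L^q$ norm at most $C_q(\eps h^\chi/\sigma)^{1/2}$ for every $q$. H\"older's inequality concludes.
\end{proof}

Let $P\in\bM_\chi^0$, $h=\sigma^\alpha\le1$ and $\rho=|y-y'|\le\sigma$. The two parts of the lemma and \eqref{N2} give
\begin{equation}\label{OS}
|P_{s,s+h}f(y)-P_{s,s+h}f(y')|\le C\big(\rho/\sigma+\eps_0^{1/2}\big)\cN_{y,\sigma}(f).
\end{equation}
For $\sigma=M\rho$, the right hand side is at most $C(M^{-1/2}+(M\eps_0)^{1/2})\rho^{1/2}[f]$. We fix $M\ge1$ large, and then take $\eps_0$ small, so that
\begin{equation}\label{OS2}
|P_{s,s+h}f(y)-P_{s,s+h}f(y')|\le\tfrac12\rho^{1/2}[f]\qquad\text{if }h=(M\rho)^\alpha\le1 .
\end{equation}

\subsection{H\"older controls}
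\begin{proof}[Proof of Lemma \ref{HOL}]
By truncation we may assume that $f$ is bounded, with $[f]\le1$. The function $v(s,y)=P_{s,t}f(y)$ is bounded and continuous. The function $\psi(s,y)=\int|\xi|P_{s,t}(y,d\xi)\ge0$ is lower semicontinuous, and $\psi(s,y)\ge|y|-1$ for $s\in[t-1,t]$. If the claim fails, then for some $\delta>0$ the function
$$v(s,y)-v(s,y')-2|y-y'|^{1/2}-\delta\psi(s,y)$$
attains a positive maximum $\mathfrak m$ on $[t-1,t]\times\R^{2d}$, at a point $(s,y,y')$ with $\rho=|y-y'|>0$. Let $h=(M\rho)^\alpha$.

If $h\ge t-s$, Lemma \ref{FREEZE}(b) gives $v(s,y)-v(s,y')\le\rho^{1/2}+C(\eps_0M\rho)^{1/2}\le2\rho^{1/2}$ for small $\eps_0$. This contradicts $\mathfrak m>0$.

If $h<t-s$, put $g(\xi)=\inf_{\xi'}\{v(s+h,\xi')+2|\xi-\xi'|^{1/2}\}$. Then $[g]\le2$ and
$$v(s+h,\cdot)-\delta\psi(s+h,\cdot)-\mathfrak m\le g\le v(s+h,\cdot).$$
Apply $P_{s,s+h}$ at $y$ to the first inequality and at $y'$ to the second. With \eqref{OS2},
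$$2\rho^{1/2}=v(s,y)-\delta\psi(s,y)-\mathfrak m-v(s,y')\le P_{s,s+h}g(y)-P_{s,s+h}g(y')\le\rho^{1/2},$$
which is absurd.
\end{proof}

\begin{lem}\label{WHOL}
Let $P\in\bM^0_\chi$, $f\in\sH$ and $0\le t-s\le\ell^\alpha\le1$. For every $x$,
$$\cN_{x,\ell}(P_{s,t}f-p_{t-s}f)\le C\eps_0^{1/4}\cN_{x,\ell}(f).$$
In particular $P_{s,t}f\in\sH$.
\end{lem}
\begin{proof}
We may again assume that $f$ is bounded, so that $[f]<\infty$. Then
$$B:=\sup_{t-\ell^\alpha\le s'\le t}\cN_{x,\ell}(P_{s',t}f)\ge\cN_{x,\ell}(f)$$
is finite by Lemma \ref{HOL}. Let $0<\rho=|y-y'|\le\ell$ and $\sigma=\eps_0^{-1/2}\rho$. We claim that the increment of $P_{s,t}f-p_{t-s}f$ between $y$ and $y'$ is at most
$$C\eps_0^{1/2}(\sigma/\ell)^{1/2}w_{x,\ell}(y)B=C\eps_0^{1/4}(\rho/\ell)^{1/2}w_{x,\ell}(y)B .$$
If $\sigma^\alpha\ge t-s$, Lemma \ref{FREEZE}(b) and \eqref{N2} bound in this way the values at $y$ and at $y'$. If $\sigma^\alpha<t-s$, we treat the two functions separately, using \eqref{N2} and $\rho/\sigma=\eps_0^{1/2}$. For $P_{s,t}f$ we apply \eqref{OS} to $P_{s+\sigma^\alpha,t}f$, and for $p_{t-s}f$ we apply Lemma \ref{FREEZE}(a).

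Thus $\cN_{x,\ell}(P_{s,t}f-p_{t-s}f)\le C\eps_0^{1/4}B$. By \eqref{HK}, $\cN_{x,\ell}(p_{t-s}f)\le C\cN_{x,\ell}(f)$. Hence $B\le C\cN_{x,\ell}(f)+C\eps_0^{1/4}B$, and $B\le C\cN_{x,\ell}(f)$ for small $\eps_0$.
\end{proof}

\subsection{Comparison of laws across scales: proof of Proposition \ref{LAW}}
We may suppose that $Y$ starts at time $0$. For $h=\ell^\alpha\le1$, let $\Delta(h)$ be the least constant such that, for each $r\ge0$ and each $f\in\sH$,
$$|\E_rf(Y_{r+h})-P_{r,r+h}f(Y_r)|\le\Delta(h)\,\ell^{-1}\cN_{Y_r,\ell}(f)\quad\text{a.s.}$$
By \eqref{N1}, it suffices to prove that $\Delta(h)\le C\omega(h)$. Comparing both terms with $p_hf(Y_r)$ through Lemma \ref{FREEZE}(b), we first get
\begin{equation}\label{INIT}
\Delta(h)\le Ch^{\chi_0},\qquad\chi_0:=\tfrac12(\chi+1/\alpha)\in(\tfrac12,\chi].
\end{equation}

Let $K\ge2$ be an integer with $Kh\le1$, and put $\Lambda=(Kh)^{1/\alpha}$ and $r_i=r+ih$. Until \eqref{REC}, constants do not depend on $K$. Writing $\mathfrak D_ig=\E_{r_i}g(Y_{r_{i+1}})-P_{r_i,r_{i+1}}g(Y_{r_i})$, we have the telescoping sum
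\begin{equation}\label{TEL}
\E_rf(Y_{r_K})-P_{r,r_K}f(Y_r)=\sum_{i=0}^{K-1}\E_r\big[\mathfrak D_i(P_{r_{i+1},r_K}f)\big].
\end{equation}
Let $n_i=\cN_{Y_{r_i},\Lambda}(f)$. By \eqref{N2}, \eqref{HK} and Lemma \ref{MOM}, $\E_rn_i\le Cn_0$. Fix $i$, and set $y=Y_{r_i}$ and $j=K-1-i$.

\smallskip
\noindent\emph{(i) Replacing $P$ by the stable kernel.} By Lemma \ref{WHOL} and \eqref{N2},
$$|\mathfrak D_i(P_{r_{i+1},r_K}f-p_{jh}f)|\le C\eps_0^{1/4}\Delta(h)\ell^{-1}(\ell/\Lambda)^{1/2}n_i .$$

\noindent\emph{(ii) The last step.} If $j=0$, \eqref{N2} gives $|\mathfrak D_if|\le\Delta(h)\ell^{-1}(\ell/\Lambda)^{1/2}n_i$.

\smallskip
\noindent\emph{(iii) The other steps.} If $j\ge1$, let $g=p_{jh}f$ and $\sigma=j^{1/\alpha}\ell\le\Lambda$. Lemma \ref{FREEZE}(a) and \eqref{N2} give
$$|D^kg(y')|\le C\sigma^{-k}(\sigma/\Lambda)^{1/2}w_{y,\Lambda}(y')\,n_i,\qquad k=1,2 .$$
In particular $|Dg(y)|\le C\ell^{-1}n_i$. Using $k=2$ when $|y'-y|\le\sigma$ and $k=1$ otherwise, we get for all $y'$
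$$|Dg(y')-Dg(y)|\le C\sigma^{-2}(\sigma/\Lambda)^{1/2}n_i\,|y'-y| .$$
Put $g_\xi(y')=g(y')-\xi\cdot y'$. For $\xi=Dg(y)$, the last bound yields
$$\cN_{y,\ell}(g_\xi)\le C(\ell/\sigma)^2(\sigma/\Lambda)^{1/2}n_i=Cj^{-3/(2\alpha)}(\ell/\Lambda)^{1/2}n_i .$$
On the other hand, the assumption on the means gives
$$|\mathfrak D_ig|\le|\xi|\,\omega(h)+\Delta(h)\ell^{-1}\cN_{y,\ell}(g_\xi).$$
Almost surely this holds for all rational $\xi$, hence for all $\xi$ by continuity. Therefore
$$|\mathfrak D_ig|\le C\ell^{-1}\big(\omega(h)+j^{-3/(2\alpha)}(\ell/\Lambda)^{1/2}\Delta(h)\big)n_i .$$

\smallskip
\noindent\emph{(iv) Iteration.} We insert these bounds in \eqref{TEL} and multiply by $\Lambda=K^{1/\alpha}\ell$:
$$\Delta(Kh)\le CK^2\omega(h)+CK^{1/(2\alpha)}\Big(K\eps_0^{1/4}+1+\sum_{j=1}^{K-1}j^{-3/(2\alpha)}\Big)\Delta(h).$$
Since $1<\alpha\le2$, the sum is at most $\sum_{j<K}j^{-1/2-1/(2\alpha)}\le CK^{1/2-1/(2\alpha)}$. So
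\begin{equation}\label{REC}
\Delta(Kh)\le CK^2\omega(h)+C\big(K^{1/2}+K^2\eps_0^{1/4}\big)\Delta(h).
\end{equation}
As $\chi_0>1/2$, we can fix $K$, and then decrease $\eps_0$, so that the coefficient of $\Delta(h)$ is at most $\frac12K^{\chi_0}$. Recall that $\omega(K^{-n}h)\le K^{-n\chi_0}\omega(h)$. After $N$ iterations,
$$\Delta(h)\le C\omega(h)\sum_{n<N}2^{-n}+2^{-N}K^{N\chi_0}\Delta(K^{-N}h).$$
By \eqref{INIT} the last term tends to $0$. \qed

\subsection{The flow equation: proof of Proposition \ref{FLOW}}
The relation $m_{h+k}=m_h+T_hm_k$ gives $m_h+T_hu_\lambda=\int_h^\infty\lambda e^{-\lambda(s-h)}m_sds$. The derivative of this integral in $h$ is $\lambda T_hu_\lambda$. We deduce
\begin{align}
u_\lambda&=\int_0^h\lambda e^{-\lambda r}m_rdr+e^{-\lambda h}(m_h+T_hu_\lambda),\label{I1}\\
m_h&=u_\lambda-T_hu_\lambda+\lambda\int_0^hT_ru_\lambda dr,\label{I2}\\
U_\lambda u_\lambda&=\int_0^\infty(\lambda s-1)e^{-\lambda s}m_sds=-\partial_\lambda u_\lambda .\label{I3}
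\end{align}
The same identities hold for $(\sF_h[F],S_h,R_\lambda,R_\lambda F)$ in place of $(m_h,T_h,U_\lambda,u_\lambda)$. Let now $\omega$ and $\bar\omega$ be as in Proposition \ref{FLOW}(ii), and let $\lambda\ge1$.

\smallskip
\noindent\emph{(i) Semigroups and resolvents.} By Proposition \ref{LAW},
\begin{equation}\label{TT}
\|(T_h-T'_h)g\|\le C\omega(h)h^{-1/(2\alpha)}[g],\qquad h\le1,
\end{equation}
and the right hand side is non decreasing in $h$. For any $h>0$, cut $[0,h]$ into $\lceil\lambda h\rceil$ equal steps and telescope. Since $[T_rg]\le2^{r+1}[g]$ by Lemma \ref{HOL}, this gives $\|(T_h-T_h')g\|\le C(1+\lambda h)2^{\lambda h}\omega(1/\lambda)\lambda^{1/(2\alpha)}[g]$. As $2<e$, we can integrate against $\lambda e^{-\lambda h}$:
\begin{equation}\label{UU}
\lambda\|(U_\lambda-U'_\lambda)g\|+\sup_{r\le1/\lambda}\|(T_r-T'_r)g\|\le C\omega(1/\lambda)\lambda^{1/(2\alpha)}[g].
\end{equation}

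\smallskip
\noindent\emph{(ii) H\"older norm of $v:=u_\lambda-u'_\lambda$.} We first need a rough bound. For $h\le1$, apply Lemma \ref{WHOL} to the coordinate functions, with $\ell=h^{1/\alpha}$. Together with $\|m_h\|\le\ell$, it gives $[m_h]\le Ch^{1/(2\alpha)}$. By Lemma \ref{HOL} and $m_{h+k}=m_h+T_hm_k$, we have $[m_h]\le C2^hh^{1/(2\alpha)}$ for all $h$. Hence $[u_\lambda]+[u'_\lambda]\le C\lambda^{-1/(2\alpha)}$, and in particular $[v]<\infty$.

For $h\le1/\lambda$, subtract the identities \eqref{I1} for $P$ and $P'$, and use \eqref{TT} with $g=u'_\lambda$:
$$\|v-e^{-\lambda h}T_hv\|\le C\omega(h)(\lambda h)^{-1/(2\alpha)}\le C\omega(1/\lambda)(\lambda h)^{1/(2\alpha)}.$$
The last inequality uses $\chi\ge1/\alpha$. The choice $h=1/\lambda$ gives $\|v\|\le C\omega(1/\lambda)$. Let $\rho=|y-y'|$. If $h:=(M\rho)^\alpha\le1/\lambda$, the same bound and \eqref{OS2} give
$$|v(t,y)-v(t,y')|\le\big(\tfrac12[v]+C\omega(1/\lambda)\lambda^{1/(2\alpha)}\big)\rho^{1/2}.$$
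For larger $\rho$ this follows from the bound on $\|v\|$. Therefore
\begin{equation}\label{VV}
[u_\lambda-u_\lambda']\le C\omega(1/\lambda)\lambda^{1/(2\alpha)}.
\end{equation}

\smallskip
\noindent\emph{(iii) The quadratic terms.} Write $e_\lambda-e'_\lambda=(U_\lambda-R_\lambda)(u_\lambda-u'_\lambda)+(U_\lambda-U'_\lambda)u'_\lambda$, and similarly for the semigroups. Apply \eqref{UU} and \eqref{VV} to the pair $(P,P')$, and also to each of $P,P'$ paired with the noise. With $\pi(\lambda):=\lambda^{1/\alpha}\omega(1/\lambda)\bar\omega(1/\lambda)$, we obtain
\begin{equation}\label{QUAD}
\lambda\|e_\lambda-e'_\lambda\|+\sup_{r\le1/\lambda}\|(T_r-S_r)u_\lambda-(T'_r-S_r)u'_\lambda\|\le C\pi(\lambda).
\end{equation}
This proves Proposition \ref{FLOW}(ii).

\smallskip
\noindent\emph{(iv) Integration of the flow.} By \eqref{I3}, $u_\lambda$ solves the linear differential equation $\partial_\lambda u_\lambda=-R_\lambda u_\lambda-e_\lambda$ in the space of bounded Borel functions. Let $J_\lambda=I-(\lambda-1)R_\lambda$, which has norm at most $2$. We claim that
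\begin{equation}\label{FL}
u_\lambda=R_\lambda\cR(P)-R_\lambda\int_1^\lambda(\mu-1)e_\mu d\mu+J_\lambda\int_\lambda^\infty e_\mu d\mu .
\end{equation}
At $\lambda=1$ this reads $u_1=\int_1^\infty(R_\mu u_\mu+e_\mu)d\mu$, which holds by \eqref{I3}. Moreover the right hand side solves the same differential equation, because $\partial_\lambda R_\lambda=-R_\lambda^2$, $\partial_\lambda J_\lambda=-R_\lambda J_\lambda$ and $(\lambda-1)R_\lambda+J_\lambda=I$. This proves \eqref{FL}.

Next, for any $F\in\bB_\chi$ and $\lambda=1/h$, identity \eqref{I2} gives
\begin{equation}\label{REP}
m_h-\sF_h[F]=\Big(I-S_h+\lambda\int_0^hS_rdr\Big)(u_\lambda-R_\lambda F)-(T_h-S_h)u_\lambda+\lambda\int_0^h(T_r-S_r)u_\lambda dr .
\end{equation}
Combining \eqref{QUAD}, \eqref{FL} and \eqref{REP},
\begin{equation}\label{MAIN}
\big\|m_h-m_h'-\sF_h[\cR(P)-\cR(P')]\big\|\le C\Big(\pi(\lambda)+\frac1\lambda\int_1^\lambda\pi(\mu)d\mu+\int_\lambda^\infty\pi(\mu)\frac{d\mu}\mu\Big).
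\end{equation}

\smallskip
\noindent\emph{(v) Conclusion.} Take $\bar\omega=\eps_0h^\chi$. Then $\pi(\mu)\le\eps_0\omega(1/\mu)$. By the definition of a gauge, the right hand side of \eqref{MAIN} is at most $C\eps_0\big(1+\frac1{1-\bar\chi}+\frac1\chi\big)\omega(h)$, hence at most $\frac12\omega(h)$ for small $\eps_0$. This gives the first half of Proposition \ref{FLOW}(i).

Conversely, let $\omega_*$ be a gauge dominating $\sF[\cR(P)-\cR(P')]$. We have just seen that if $\omega$ dominates $m-m'$, so does $\omega_*+\omega/2$. Starting from $\omega=2\eps_0h^\chi$ and iterating, we find that $2\omega_*$ dominates $m-m'$.

For the last two assertions, let $P'$ be the noise. Assertion (iii) is \eqref{MAIN} with $\pi(\mu)=\|P\|_\chi^2\mu^{-\chi_2}$. In assertion (iv) we can take $\pi(\mu)=O(\mu^{1/\alpha-2\vartheta})$, which is integrable. So $\cC(P)$ converges, and for $F=\cR(P)-\cC(P)$ identity \eqref{FL} becomes
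$$u_\lambda-R_\lambda F=R_\lambda\int_\lambda^\infty(\mu-1)e_\mu d\mu+J_\lambda\int_\lambda^\infty e_\mu d\mu=O(\lambda^{1/\alpha-2\vartheta}).$$
We conclude with \eqref{REP} and \eqref{QUAD}. \qed

\section{Dynamics of the \emph{formal} SDE \eqref{SDE}}\label{S4}
Here $\chi>1/\alpha$. Property \eqref{DAV} only concerns small $h$, so it is invariant under the rescaling of Remark \ref{SCAL}. The same is true of condition (c) in Theorem \ref{T4}. When dealing with these properties, we may thus assume that finitely many given processes and drifts are as small as we wish.

\subsection{The Young regime: proof of Theorem \ref{T3}}
By \eqref{ZERO}, a process has at most one drift. By Proposition \ref{FLOW}(iv) with $\vartheta=\chi$, every $P\in\bM^0_\chi$ has the drift $\cR(P)-\cC(P)$. For $P,P'\in\bM_\chi^0$, Proposition \ref{FLOW}(i) and (ii) give, for small $\eps_0$,
$$\|\cC(P)-\cC(P')\|_\chi\le\|\cC(P)-\cC(P')\|\le C\eps_0\|\cR(P)-\cR(P')\|_\chi\le\tfrac12\|\cR(P)-\cR(P')\|_\chi .$$
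So two elements of $\bM^0_\chi$ with the same drift have the same renormalized drift, and they coincide. If $\|F\|_\chi\le\eps_0/8$, the map $G\mapsto F+\cC(Q^G)$ is a contraction of the closed ball of radius $\eps_0/4$ in $\bB_\chi$. For its fixed point $G$, the process $Q^G$ has drift $F$. By scaling, the bijection follows.

Finally, $A_r-\sum_im_{r_{i+1}-r_i}(Z_{r_i})$ is a sum of orthogonal terms, and tends to $0$ in $L^2$ since $A$ has zero energy. Replacing $m$ by $\sF[F]$ costs $O(\sum_i(r_{i+1}-r_i)^{\chi_2})$, which tends to $0$ as $\chi_2>1$. \qed

\subsection{Below the Young threshold: proof of Theorem \ref{T4}}
Now $\chi<\chi_2<1$. The next lemma, proved in Appendix \ref{APP}, says that a counterterm can be generated by a small oscillating drift.

\begin{lem}\label{HIDE}
Assume $\chi_2<1$. For $a,c\in C_b^\infty$ and $\delta>0$, there is $H\in C^\infty_b$ such that $\|H\|_\chi\le\delta$ and
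$$\big\|m_h^{a+c+H}-m_h^a-\sF_h[H]\big\|\le\delta h^{\chi_2},\qquad h\le1 .$$
\end{lem}

\noindent\emph{Existence.} After rescaling, $\|F\|_\chi<\eps_0/4$. By Proposition \ref{FLOW}(iii), $Q^{F+G}$ has drift $F$ for every small $G\in\bB_{\chi_2}$. These processes are distinct.

\smallskip
\noindent\emph{(a) implies (b).} From \eqref{DAV}, $\|u_\lambda-R_\lambda F\|=O(\lambda^{-\chi_2})$. Apply \eqref{LIN} with $w_\lambda=u_\lambda-R_\lambda F$.

\smallskip
\noindent\emph{(b) implies (a).} By Proposition \ref{FLOW}(iii) and scaling, $P$ has some drift $G$. By the previous implication, $\cR(P)-G\in\bB_{\chi_2}$. So $F-G\in\bB_{\chi_2}$, and $F$ is a drift of $P$ too.

\smallskip
\noindent\emph{(c) implies (a).} The norms $\|P^{b_n}\|_\chi$ are bounded. Lemma \ref{MOM} provides uniform integrability, so $m_h^{b_n}\to m_h$ pointwise. The functions $R_1b_n$ are bounded, and tend weak-$*$ to $R_1F$ because $1-\cL$ is injective. Hence $\sF_h[b_n]\to\sF_h[F]$ weak-$*$. The uniform bound passes to the limit almost everywhere, and then everywhere by continuity.

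\smallskip
\noindent\emph{(a) implies (c).} After rescaling, $P=Q^G$, and $G-F\in\bB_{\chi_2}$ since (a) implies (b). Let $F_n,G_n\in C_b^\infty$ be obtained from $F,G$ with the same space-time mollifiers. By Theorem \ref{T2}, $Q^{G_n}=P^{a_n}$ with $a_n\in C_b^\infty$. By Proposition \ref{FLOW}(iii),
$$\|m^{a_n}_h-\sF_h[F_n]\|\le\big(C+\|G-F\|_{\chi_2}\big)h^{\chi_2}.$$
Lemma \ref{HIDE} with $a=a_n$, $c=F_n-a_n$ and $\delta=1/n$ provides a field $H_n$. Set $b_n=F_n+H_n$. This sequence is bounded in $\bB_\chi$, tends to $F$, and satisfies \eqref{DAV} uniformly in $n$. Moreover $\|m_h^{b_n}-m_h^{a_n}\|\le2h^\chi/n$, and $\|P^{a_n}\|_\chi\le\eps_0/2$ by \eqref{NORMS}. For large $n$ we thus have $P^{b_n}\in\bM^0_\chi$ and, by Proposition \ref{FLOW}(i), $\|\cR(P^{b_n})-G_n\|_\chi\le3/n$. Theorem \ref{T2}(i) gives $P^{b_n}\to P$. \qed

\begin{REM}\label{NEED}
In the last step, (a) was only used for the uniform version of \eqref{DAV}. So for \emph{any} $F\in\bB_\chi$ and \emph{any} $P\in\bM_\chi$ there are smooth $b_n\to F$ with $P^{b_n}\to P$. Below the Young threshold, convergence of the drifts alone says nothing about the limit. By Theorem \ref{T2}(i), the missing information is exactly the limit of the renormalized drifts.
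\end{REM}

\section{Further properties}\label{S5}
\subsection{Automatic continuity}
The following argument iterates the one step approximation of Fournier and Printems \cite{FP}.

\begin{PROP}\label{AUTO}
If $\chi>1/\alpha$, conditions (i) and (ii) of Definition \ref{D2} imply (iii).
\end{PROP}
\begin{proof}
Let $f$ be bounded and Lipschitz, $h=t-s\le1$ and $t_k=t-2^{-k}h$. Then
$$P_{s,t}f-p_hf=\sum_{k\ge0}P_{s,t_k}\big(P_{t_k,t_{k+1}}-p_{t_{k+1}-t_k}\big)p_{t-t_{k+1}}f .$$
By Lemma \ref{MOM} and \eqref{HK}, the $k$-th term is at most $C\|P\|_\chi(2^{-k}h)^{\chi-1/\alpha}\|f\|$. So $P_{s,t}(x,\cdot)$ is within $O(h^{\chi-1/\alpha})$ of the stable kernel in total variation. Let now $s_0<t$ be arbitrary and $\delta$ small. For $|s-s_0|<\delta/2$, $P_{s,t}f(x)$ is within $O(\delta^{\chi-1/\alpha})$ of $p_{s_0+\delta-s}(P_{s_0+\delta,t}f)(x)$, which is continuous in $(s,x)$. This gives continuity at $s_0$. Continuity at $s_0=t$ follows from Lemma \ref{MOM}.
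\end{proof}

\subsection{Optimality of the range}
Outside \eqref{A}, the renormalized drift no longer identifies limits. The first example below is the usual Peano type one, see e.g.\ \cite{GG}. The second is the classical enhancement of diffusivity by a shear flow.

\begin{PROP}
Assume that $0<\chi<1/\alpha$, or that $\alpha=2$, $\chi=1/2$ and $d\ge2$. For every $\eps>0$ there are drifts $b_n^\pm\in\bC$ with $\|P^{b_n^\pm}\|_\chi\le2\eps$, such that $\cR(P^{b_n^+})$ and $\cR(P^{b_n^-})$ have the same limit, while the laws of the two sequences of solutions started at $(0,0)$ have no common limit point.
\end{PROP}
\begin{proof}
Let $\mathbf e$ be the first basis vector. In the first case, set $\delta_n=\eps n^{-\chi}+2/n$ and
$$b_n(t,x)=\eps\chi(|t|+1/n)^{\chi-1}\max(-1,\min(1,nx_1))\,\mathbf e,\qquad b_n^\pm(t,x)=b_n(t,x\pm\delta_n\mathbf e).$$
Then $\|m_h\|\le2\eps h^\chi$. Along a subsequence, the bounded functions $R_1\cR(P^{b_n})$ converge weak-$*$, and their translates by $\pm\delta_n\mathbf e$ have the same limit. Since $t^{-\chi}\mW_t\to0$ a.s.\ as $t\to0$, there is $t_0>0$ such that, with probability at least $3/4$, $|\mW_t|\le\eps t^\chi/2$ on $[0,t_0]$. On this event the two solutions satisfy, for $t\le t_0$,
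$$\pm X_t^{1}=\eps\big((t+1/n)^\chi-n^{-\chi}\big)\pm\mW^1_t\ge\eps t^\chi/2-\eps n^{-\chi},$$
so their laws stay apart.

In the second case, take $b^+_n=\eps n\sin(nx_2)\mathbf e$ and $b_n^-=0$. Then $\|m_h\|\le\eps\min(nh,2/n)\le2\eps h^{1/2}$, and $\cR(P^{b_n^+})\to0$. By It\^o's formula, $X^1_t=\mW_t^1+2\eps\int_0^t\cos(n\mW^2_s)d\mW^2_s+O(1/n)$. This converges to a Brownian motion of variance $(1+2\eps^2)t$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{HIDE}}\label{APP}
We use the classical fact that a fast travelling wave creates a mean drift at second order. Here constants may depend on $a$ and $c$, and $n$ is a large frequency. Let $\varrho\in C_b^\infty$, let $k,\sigma$ be integers, and let $\phi=knx_j+\sigma n^\alpha t$. Then
\begin{equation}\label{WAVE}
\cL(\varrho e^{i\phi})=n^\alpha\big(i\sigma-\mathfrak c_j|k|^\alpha\big)\varrho e^{i\phi}+O(n^{\alpha-1}),
\end{equation}
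where $\mathfrak c_j>0$ by non degeneracy. This is clear for $\alpha=2$. For $\alpha<2$, the cross term is bounded by $C\int(|y|\wedge1)(n|y|\wedge1)\nu(dy)=O(n^{\alpha-1})$, where $\nu$ is the L\'evy measure.

Put $\kappa=(\alpha-1)/2$, $\varrho_0=(1+\|c\|)^{1/2}$, $\varrho_j=(2\varrho_0^2+2c_j)^{1/2}$ for $1\le j\le d$, and
$$\psi_j=n^{-1-\kappa}\big(\varrho_j\sin(nx_j+n^\alpha t)+\varrho_0\sin(2nx_j-n^\alpha t)\big),\qquad H=-\cL\psi,\qquad b=a+c+H .$$
We have $\|H\|=O(n^\kappa)$, $\|D\psi\|=O(n^{-\kappa})$ and $\sF_h[H]=\psi-S_h\psi$. Hence
$$\|\sF_h[H]\|\le C\min(hn^\kappa,n^{-1-\kappa})\le Ch^\chi n^{\alpha\chi-1-\kappa}.$$
The condition $\chi_2<1$ means that $\alpha\chi<1+\kappa$, so $\|H\|_\chi\to0$. Let $\mathfrak r_h=m^b_h-m_h^a-\sF_h[H]$. As $\chi_2<1$, it suffices to show that $\|\mathfrak r_h\|\le Ch$ uniformly in $n$, and that $\sup_{h\le1}\|\mathfrak r_h\|\to0$.

For the first bound, It\^o's formula for $r\mapsto\sF_{h-r}[H](Z^b_r)$ gives
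$$\int_0^hT^b_rH\,dr-\sF_h[H]=\int_0^hT^b_r\big(b\cdot D\sF_{h-r}[H]\big)dr=O(h),$$
since $\|b\|\,\|D\psi\|=O(1)$. The other contributions to $\mathfrak r_h$ are time integrals of the bounded fields $a$ and $c$.

For the second bound, we expand $H\cdot D\psi_j=H_j\partial_j\psi_j+O(1/n)$ using \eqref{WAVE}. The non oscillating part is $-\varrho_j^2/2+\varrho_0^2=-c_j$. Up to $O(1/n)$, the rest is a finite sum of terms $\varrho e^{i\phi}$ with $1\le|k|\le4$ and $\varrho$ independent of $n$. By \eqref{WAVE} again, there is a real field $\tilde\psi\in C_b^\infty$ such that
$$c+H\cdot D\psi=-\cL\tilde\psi+O(1/n),\qquad\|\tilde\psi\|=O(n^{-\alpha}),\qquad\|D\tilde\psi\|=O(n^{-2\kappa}).$$
So $\Theta=\psi+\tilde\psi$ satisfies $b+(\cL+b\cdot D)\Theta=a+O(n^{-\kappa})$. Let $Y^a$ and $Y^b$ be the strong solutions started at $z=(t,x)$ and driven by the same noise. For $r\le1$, It\^o's formula yields
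$$Y_r^b=x+\int_0^ra(Z^b_s)ds+\mW_r+\Theta(z)-\Theta(Z^b_r)+\mathcal M_r+O(n^{-\kappa}),$$
where $\mathcal M$ is a martingale with $\E|\mathcal M_r|^2\le C\|\Theta\|^{2-\alpha}\|D\Theta\|^\alpha\to0$. Since $a$ is Lipschitz, Gronwall's lemma gives $\sup_{z,\,r\le1}\E|Y_r^b-Y_r^a|\to0$. Therefore $\sup_{h\le1}\|\mathfrak r_h\|\to0$. \qed

\end{document}
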